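\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\vol}{vol}
\newcommand{\e}{\mathbf{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Quantum Invariant, Flat Connections, and Lattice Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every closed oriented Seifert manifold and every compact simple simply connected gauge group, we prove that the Witten--Reshetikhin--Turaev invariant has an asymptotic expansion whose phases are Chern--Simons invariants of flat connections. When the base is orientable the expansion is in powers of $N^{-1/2}$, which proves the asymptotic expansion conjecture for these manifolds. Otherwise logarithms can occur: the SU(2) invariant of the Hantzsche--Wendt manifold grows as $\sqrt N\log N$, so the conjecture is false in its usual form. For SU(2) and Seifert homology spheres we find the exact order of growth at each Chern--Simons value, which proves the growth rate conjecture for them. We also prove Hikami's conjecture on non-vanishing Eichler integrals and lattice points for any number of singular fibers.
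\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a compact simple simply connected Lie group, and put $\e(x)=\mathrm{e}^{2\pi\I x}$. Witten~\cite{Wit89} attached to a closed oriented 3-manifold $X$ the path integral $\int\e(k\CS(A))\,\mathcal{D}A$, where
\begin{equation}\label{CS}
 \CS(A)=\frac12\int_X\Bigl\langle A\wedge\bigl(dA+\tfrac13[A\wedge A]\bigr)\Bigr\rangle \mod 1 .
\end{equation}
Its rigorous counterpart is the Witten--Reshetikhin--Turaev (WRT) invariant~\cite{RT}. We denote it by $Z(X;N)$, with $N=k+h^\vee$ and $Z(S^2\times S^1;N)=1$.

Let $\CS(X)$ be the finite set of values of \eqref{CS} on flat connections. The \emph{asymptotic expansion conjecture} \cite{And,Oht} says that
\begin{equation}\label{AEC}
 Z(X;N)\simeq\sum_{S\in\CS(X)}\e(NS)\,W_S(N)\qquad(N\to\infty)
\end{equation}
with Puiseux series $W_S$ in $1/N$. The \emph{growth rate conjecture} \cite{And}, \cite[Conj.~7.9]{Oht} says that the leading exponent of $W_S$ is the largest generic value of $\frac12(h^1_A-h^0_A)$ on the flat connections with $\CS(A)=S$. Here $h_A^i=\dim H^i(X,d_A)$.

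Most is known for SU(2) and the Seifert homology spheres $\Sigma(p_1,\dots,p_M)$. Lawrence and Rozansky~\cite{LR} wrote the invariant as an integral plus residues, and Lawrence and Zagier~\cite{LZ} related $\Sigma(2,3,5)$ to an Eichler integral. Hikami extended this relation to $M=3$~\cite{Hik3}, to $M=4$~\cite{Hik4}, and to general $M$~\cite{HikM} (see also \cite{AM,MT}). In \cite{Hik4} he gave the exact asymptotic expansion for $M=4$, counted its dominating terms by lattice points in a simplex, and conjectured this count for all $M$. Recently Andersen, Han, Li, Misteg{\aa}rd, Sauzin and Sun~\cite{AHLMSS} proved \eqref{AEC} for all $M$, together with the upper bound in the growth rate conjecture.

For other Seifert manifolds and SU(2), Hansen~\cite{Han}, following Rozansky~\cite{Roz}, proved \eqref{AEC} when the base is orientable of positive genus, non-orientable of even genus, $S^2$ with at most three singular fibers, or $\mathbb{RP}^2$ with at most one. He left the remaining cases over $S^2$ as a conjecture. Charles~\cite{Cha} studied the leading coefficients, and Murakami~\cite{Mur} found an expansion with explicit rational phases for negative definite plumbings. For general $G$, the conjecture was proved for mapping tori of finite order~\cite{And,AH}, and the expansion for lens spaces was computed in~\cite{HT}.

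Our purpose is to treat all Seifert manifolds and all $G$, and to make the result sharp in the setting of \cite{Hik4}. We prove the following.
\begin{itemize}
\item The expansion \eqref{AEC} holds for every $G$ and every Seifert manifold with orientable base. For a non-orientable base it holds once powers of $\log N$ are allowed (Theorem~\ref{thm:AEC}).
\item Logarithms do occur, so \eqref{AEC} is false as stated (Theorem~\ref{thm:HW}). Such terms were allowed for in work on mapping tori~\cite{AP}, but we know of no earlier example in which they were shown to be present.
\item For SU(2) and $\Sigma(p_1,\dots,p_M)$, the upper bound of \cite{AHLMSS} is attained at every Chern--Simons value (Theorem~\ref{thm:growth}).
\item The lattice point conjecture of \cite{Hik4} holds for all $M$ (Theorem~\ref{thm:lattice}).
\end{itemize}
The first proof uses the character sums of two-dimensional gauge theory~\cite{Wit91}, and is close in spirit to the localization of Beasley and Witten~\cite{BW}. For the third, the difficulty is that flat connections with the same Chern--Simons invariant can contribute with opposite signs. We find a Galois automorphism that makes all the signs agree.

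Section~\ref{sec:pre} collects the formula for the invariant, the Chern--Simons invariants, and a positivity property of Bernoulli polynomials. Section~\ref{sec:general} proves the general expansion, and Section~\ref{sec:sphere} treats homology spheres. Examples, including the counterexample, are in Section~\ref{sec:ex}. We end with some open questions.

\section{Preliminaries}\label{sec:pre}

\subsection{The WRT Invariant of the Seifert Manifold}

Let $\ft$ be the Lie algebra of a maximal torus of $G$, let $r=\dim\ft$, and let $\Lambda=\ker(\exp|_\ft)$ be the coroot lattice. The invariant inner product is normalized so that short coroots have squared length $2$, and it identifies $\ft$ with its dual. Then $\Lambda$ is even, the weight lattice is $\Lambda^*\supset\Lambda$, and each coroot $\alpha^\vee$ is an integer multiple of $\alpha$. We write $W$ for the Weyl group, $w_0$ for its longest element, and $t^*=-w_0t$. The half sums of the positive roots and coroots are $\rho$ and $\rho^\vee$, and $\fA$ is the open fundamental alcove of $W\ltimes\Lambda$. The Weyl denominator is
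\[
 \Delta(y)=\prod_{\alpha>0}2\sin\pi\ip{\alpha}{y}=\mathrm{const}\cdot\sum_{w\in W}\det(w)\,\e(\ip{w\rho}{y}).
\]

Let $\Sigma_0$ be a compact oriented surface of genus $g$ with boundary circles $x_1,\dots,x_M$ and $x_1',\dots,x_b'$, where $g=0$ if $b>0$. Let $x_0$ be the fiber of $\Sigma_0\times S^1$. The same letters denote coordinates in $\mathbb{R}/\Z$ on these circles. To $x_j\times S^1$ we attach a solid torus with meridian $p_jx_j+q_jx_0$, where $p_j>0$ and $q_j$ are coprime. To $x'_i\times S^1$ we attach the orientable circle bundle over a M\"obius band, so that $x_i'$ bounds a section. Every closed oriented Seifert manifold $X$ arises in this way, and the base is orientable exactly when $b=0$. Adding fibers with $(p_j,q_j)=(1,0)$, we assume $M\ge3$. We fix integers with $q_jq_j^*-p_jp_j^*=1$, and set
\[
 m=M+2g+b-2,\qquad E=-\sum_j\frac{q_j}{p_j},\qquad
 U_j(y,\nu)=\frac{q_j|y|^2-2\ip{y}{\nu}+q_j^*|\nu|^2}{2p_j}.
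\]

\begin{prop}[Hansen--Takata \cite{HT}]\label{prop:HT}
There are constants $c\in\mathbb{C}$ and $c'\in\mathbb{R}$, with $|c|=\vol(\Lambda)^{m-M}\prod_jp_j^{-r/2}$, such that
\begin{gather}
 Z(X;N)=c\,\mathrm{e}^{\I c'/N}N^{r(m-M)/2}\sum_{\lambda\in\Lambda^*\cap N\fA}
 \frac{\varepsilon_\lambda^{\,b}}{\Delta(\lambda/N)^{m}}\prod_{j=1}^MF_j(\lambda/N),\label{HT}\\
 F_j(y)=\sum_{\nu\in\Lambda/p_j\Lambda}\e\bigl(-NU_j(y,\nu)\bigr)\,\Delta\Bigl(\frac{y-q_j^*\nu}{p_j}\Bigr).\notag
\end{gather}
Here $\varepsilon_\lambda=\e(\ip{\lambda-\rho}{\rho^\vee})$ if $\lambda^*=\lambda$, and $\varepsilon_\lambda=0$ otherwise. The factor $\varepsilon_\lambda^{\,b}$ is absent when $b=0$.
\end{prop}

In \cite{HT}, $\varepsilon_\lambda$ is the Frobenius--Schur sign of the quantum module of highest weight $\lambda-\rho$. It is constant in the quantum parameter, so we have inserted its classical value. The substitutions $\nu\mapsto w\nu$ and $\nu\mapsto\nu+q_j\eta$, with $\eta\in\Lambda$, show that $F_j$ is anti-invariant under $W\ltimes\Lambda$ on $\Lambda^*/N$. We orient $X$ as $\Sigma_0\times S^1$. The overall sign in \eqref{CS} is a convention, and we have taken the one that goes with \eqref{HT}.

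\subsection{Flat Connections}\label{sec:flat}

Fix $y\in\overline{\fA}$, with $y^*=y$ if $b>0$. Let $H$ be the identity component of the centralizer of $h=\exp y$, with Lie algebra $\fh$. Its roots are the $\alpha$ with $\ip{\alpha}{y}\in\Z$, and $R_y^+$ denotes those which are positive on $\fA-y$. We write $W_y$, $\rho_y$ and $\Lambda_y$ for its Weyl group, Weyl vector and coroot lattice. Then $\ip{y}{\Lambda_y}\subset\Z$, and $y-wy\in\Lambda_y$ for $w\in W_y$. The universal cover of $H$ is $\widetilde H=\fz\times K$, with $\fz$ the center of $\fh$ and $K$ compact. The map $\exp:\ft\to\widetilde H$ has kernel $\Lambda_y$, and it sends $\Lambda$ and $\rho^\vee$ into the center.

The principal SU(2) subgroup of $G$ contains a representative $\dot w_0$ of $w_0$ with $\dot w_0^2=\exp\rho^\vee$, which is central in $G$. If $b>0$, then $\dot w_0$ inverts $h$, and conjugation by it lifts to an involution $\sigma$ of $\widetilde H$. Since $-w_0$ preserves $\fA$ and $y$, this involution maps $R_y^+$ to $-R_y^+$.

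For $\vec\theta\in\ft^M$ and $z=(k_i,k_i',n_i,u_j)\in\mathcal{Y}:=K^{2g}\times\widetilde H^b\times K^M$, we define
\[
 \Pi_{\vec\theta}(z)=\exp(b\rho^\vee)\prod_{i=1}^g[k_i,k_i']\prod_{i=1}^bn_i\sigma(n_i)\prod_{j=1}^Mu_j\exp(\theta_j)u_j^{-1}\in\widetilde H .
\]
When $\nu_j:=p_j\theta_j+q_jy$ lies in $\Lambda$ for all $j$, we put $\vartheta_j=(y-q_j^*\nu_j)/p_j=-q_j^*\theta_j-p_j^*y$ and
\begin{equation}\label{S}
 S(y,\vec\theta)=b\ip{y}{\rho^\vee}-\sum_jU_j(y,\nu_j)
 =b\ip{y}{\rho^\vee}+\frac12\sum_j\bigl(\ip{y}{\theta_j}+\ip{\nu_j}{\vartheta_j}\bigr).
\end{equation}
Adding $\eta\in\Lambda$ to $\theta_1$ multiplies $\Pi_{\vec\theta}$ by $\exp\eta$, and adds $\ip{\eta}{y}$ to $S$ modulo $1$.

\begin{prop}\label{prop:CS}
If all $\nu_j\in\Lambda$ and $\Pi_{\vec\theta}(z)=1$ has a solution, then $S(y,\vec\theta)\in\CS(X)$.
\end{prop}

\begin{proof}
As in Kirk and Klassen~\cite{KK}, we use the variation formula on a 3-manifold $Y$ with boundary,
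\begin{equation}\label{var}
 \frac{d}{ds}\CS_Y(A_s)=\int_Y\langle\dot A_s\wedge F_{A_s}\rangle+\frac12\int_{\partial Y}\langle\dot A_s\wedge A_s\rangle .
\end{equation}
Let $\Sigma$ be the union of $\Sigma_0$ and the M\"obius bands, and let $X_0\to\Sigma$ be the complement of the solid tori.

On each band take the flat bundle with holonomy $\dot w_0$. Near the boundary, trivialize it so that the connection is $\rho^\vee dx_i'$, and glue it to the trivial bundle on $\Sigma_0$. The transition functions lie in $H$ or in $H\dot w_0$, according as the orientation is preserved or reversed. We use two $\fh$-valued connections on this bundle, both equal to $\theta_jdx_j$ near $x_j$. The connection $B_1$ is the given one on the bands, and any $\ft$-valued extension on $\Sigma_0$.

The connection $B_0$ is flat, and is built from a solution $z$. Deform the holonomy on the $i$-th band from $\dot w_0$ to $n_i\dot w_0$, along a path from $1$ to $n_i$ in $\widetilde H$. The boundary holonomy, computed in $\widetilde H$, becomes $n_i\sigma(n_i)\exp\rho^\vee$. The relation $\Pi_{\vec\theta}(z)=1$ gives a flat $\widetilde H$-bundle on $\Sigma_0$ with the required boundary holonomies. The boundary trivializations extend over $\Sigma_0$ because $\widetilde H$ is connected and simply connected.

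Since $H$ centralizes $h$ and $\dot w_0$ inverts it, we can pull $(1-s)B_0+sB_1$ back to $X_0$ and insert the holonomy $h$ along the fibers. Over $\Sigma_0\times S^1$ we use the gauge $\exp(x_0y)$. Near $x_j\times S^1$ the connection is then $\theta_jdx_j+y\,dx_0$. Its periods are $\nu_j$ on the meridian and $\vartheta_j$ on the longitude $-q_j^*x_j-p_j^*x_0$, and these two curves give the same orientation as $(x_j,x_0)$. As $\nu_j\in\Lambda$, the connection extends flatly over the solid torus. We obtain connections $A_s$ on $X$, with $A_0$ flat. The form $\langle\dot A_s\wedge F_{A_s}\rangle$ is supported in $X_0$ and is locally pulled back from a surface, so it vanishes. Hence $\CS(A_0)=\CS(A_1)$.

We compute $\CS(A_1)$ piece by piece. On $\Sigma_0\times S^1$ we have $A_1=B_1+y\,dx_0$, and Stokes' theorem gives $\frac12\ip{y}{b\rho^\vee+\sum_j\theta_j}$. On the $j$-th solid torus, replace $\vartheta_j$ by $s\vartheta_j$ with $0\le s\le1$. On a piece over a M\"obius band, replace $y$ by $sy$. Both families are flat. At $s=0$ the connection and a trivialization are pulled back from a surface, so the integral is zero. The boundaries of these pieces are oriented oppositely to that of $\Sigma_0\times S^1$, and \eqref{var} gives $\frac12\ip{\nu_j}{\vartheta_j}$ and $\frac12\ip{y}{\rho^\vee}$ respectively. The total is \eqref{S}.
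\end{proof}

\subsection{Bernoulli Polynomials}

Let $B_k$ be the Bernoulli polynomial. Its periodic version, which agrees with it on $(0,1)$, is
\begin{equation}\label{Fourier}
 \overline B_k(x)=-\frac{k!}{(2\pi\I)^k}\sum_{n\ne0}\frac{\e(nx)}{n^k}\qquad(k\ge1),
\end{equation}
and $\overline B_0=1$. For $d\ge3$ and $\vec\theta\in(0,1)^d$ we set
\begin{equation}\label{v}
 v(\vec\theta)=\sum_{\epsilon\in\{\pm1\}^d}\epsilon_1\cdots\epsilon_d\,\overline B_{d-2}\Bigl(\frac12\sum_j\epsilon_j\theta_j\Bigr)
 =\frac{8\,(d-2)!}{\pi^{d-2}}\sum_{n\ge1}\frac{\prod_j\sin\pi n\theta_j}{n^{d-2}} .
\end{equation}
A vertex of the unit cube is called even or odd according to the sum of its coordinates. Let $\delta(\vec\theta)$ be the $\ell^1$-distance from $\vec\theta$ to the set of odd vertices. Let $\cC(\theta)$ be the conjugacy class in SU(2) with eigenvalues $\mathrm{e}^{\pm\pi\I\theta}$.

Up to a constant, $v$ is Witten's volume of a moduli space of flat connections~\cite{Wit91}, and $\delta\ge1$ is the system of inequalities of Biswas~\cite{Bis}. We include a proof of what we need.

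\begin{lemma}\label{lem:pos}
\textup{(i)} If $\delta(\vec\theta)<1$, then $\overline B_k(\frac12\sum_j\epsilon_j\theta_j)$ is a polynomial in $\epsilon$ of degree at most $k$. Moreover $v(\vec\theta)=0$ and $1\notin\prod_j\cC(\theta_j)$.

\textup{(ii)} If $\delta(\vec\theta)>1$, then $v(\vec\theta)>0$ and $1\in\prod_j\cC(\theta_j)$.
\end{lemma}

\begin{proof}
(i) Let $\vec u$ be an odd vertex with $\sum_j|\theta_j-u_j|<1$. Modulo $1$, the argument of $\overline B_k$ equals $\frac12+\frac12\sum_j\epsilon_j(\theta_j-u_j)$, which lies in $(0,1)$. This proves the first claim, and $v=0$ follows because $d-2<d$. In the round metric, $\cC(\theta_j)$ is at distance $\pi|\theta_j-u_j|$ from $(-1)^{u_j}$. So every product is at distance less than $\pi$ from $-1$.

(ii) For $d=3$ the hypothesis reads $\sum_j\theta_j<2$ and $\theta_i<\theta_j+\theta_k$. These are the inequalities for a spherical triangle, and the first sum in \eqref{v} gives $v=2$.

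For $d\ge4$ write $\vec\theta=(\theta',\theta'')$ with $\theta''\in(0,1)^2$. Parseval's identity gives
\begin{equation}\label{rec}
 v(\vec\theta)=\frac{d-2}{4}\int_0^1v(\theta',x)\,v(x,\theta'')\,dx .
\end{equation}
By (i) and induction, the integrand is non-negative except at finitely many $x$. Let $a_0,a_1$ be the distances from $\theta'$ to the even and odd vertices, and let $b_0,b_1$ be those from $\theta''$. All four are positive. We have $a_0+a_1>1$ and $b_0+b_1>1$, since both points are interior to cubes of dimension at least $2$. The hypothesis says that $a_0+b_1>1$ and $a_1+b_0>1$. Hence the interval
\[
 \max(0,1-a_1,1-b_1)<x<\min(1,a_0,b_0)
\]
is not empty. On it $\delta(\theta',x)>1$ and $\delta(x,\theta'')>1$, so $v(\vec\theta)>0$. For such $x$ the class $\cC(x)=\cC(x)^{-1}$ lies in both partial products, so $1$ lies in the full product.
\end{proof}

\section{Quantum Invariant and Oscillatory Integrals}\label{sec:general}

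\begin{theorem}\label{thm:AEC}
Let $X$ be a closed oriented Seifert manifold, and let $G$ be a compact simple simply connected Lie group. Then, as $N\to\infty$,
\begin{equation}\label{logexp}
 Z(X;N)\simeq\sum_{S\in\CS(X)}\e(NS)\sum_{\alpha,k}c_{S,\alpha,k}\,N^{\alpha}(\log N)^k .
\end{equation}
The exponents $\alpha$ are rational, bounded above, and have bounded denominators, and $k$ takes finitely many values in $\Z_{\ge0}$. If the base is orientable, then only $k=0$ and $\alpha\in\frac12\Z$ occur.
\end{theorem}

The sign $\simeq$ means that, for each $L$, keeping the terms with $\alpha\ge-L$ leaves an error $o(N^{-L})$. An expansion of this form with any finite set of phases in $\mathbb{R}/\Z$ is unique, because $|\sum_Sc_S\e(NS)|^2$ has mean value $\sum_S|c_S|^2$.

The proof rests on two lemmas. Fix $y$ as in Section~\ref{sec:flat}, and put
\[
 \varpi(t)=\prod_{\alpha\in R_y^+}\ip{\alpha^\vee}{t},\qquad
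 \cA_\mu(t)=\sum_{w\in W_y}\det(w)\,\e(\ip{w\mu}{t}),\qquad Q(t)=\frac E2|t|^2 .
\]
The set $\Lambda^*-Ny$ is $W_y$-invariant and pairs integrally with $\Lambda_y$. Let $D_N$ be the set of its strictly dominant elements. For $\mu\in D_N$, the representation $V_\mu$ of $\widetilde H$ with highest weight $\mu-\rho_y$ has character $\ch_\mu=\cA_\mu/\cA_{\rho_y}$ and dimension $d_\mu=\varpi(\mu)/\varpi(\rho_y)$.

On $K$ we take the Haar probability measure. On $\fz$ we take a smooth compactly supported probability density whose translates by $\Lambda\cap\fz$ add up to a constant. This defines a smooth compactly supported measure $dz$ on $\mathcal Y$. Below, ``const'' is a non-zero number depending only on $G$, $X$ and $y$.

\begin{lemma}\label{lem:char}
For $\mu\in D_N$ and $\vec\theta\in\ft^M$,
\[
 \varepsilon_{Ny+\mu}^{\,b}\frac{\prod_j\cA_\mu(\theta_j)}{\varpi(\mu)^m}
 =\mathrm{const}\cdot\e(Nb\ip{y}{\rho^\vee})\prod_j\cA_{\rho_y}(\theta_j)\int_{\mathcal Y}\varpi(\mu)\ch_\mu\bigl(\Pi_{\vec\theta}(z)\bigr)dz .
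\]
\end{lemma}

\begin{proof}
By Schur orthogonality, the average of $[k,k']$ acts on $V_\mu$ by the scalar $d_\mu^{-2}$, and that of $u\exp(\theta)u^{-1}$ by $\ch_\mu(\exp\theta)/d_\mu$. The central element $\exp(b\rho^\vee)$ acts by $\e(b\ip{\mu-\rho_y}{\rho^\vee})$. We claim that the average of $n\sigma(n)$ acts by $\delta_{\mu,\mu^*}/d_\mu$. Multiplying these scalars and taking the trace then proves the lemma.

The claim computes a twisted Frobenius--Schur indicator (cf.~\cite{KM}). An element $\zeta\in\fz$ contributes $\e(\ip{\mu-\mu^*}{\zeta})$, and $\mu-\mu^*\in\Lambda^*$. So the integral over $\fz$ is $1$ if $\mu$ and $\mu^*$ agree on $\fz$, and $0$ otherwise. The average over $K$ commutes with $K$, by the substitution $n\mapsto un\sigma(u)^{-1}$, so it is a scalar operator. Its trace is the trace of the flip on the $K$-invariants of $V_\mu\otimes(V_\mu\circ\sigma)$. A highest weight vector $v_+$ of $V_\mu$ is a lowest weight vector of $V_\mu\circ\sigma$, of weight $-(\mu-\rho_y)^*$. Thus the invariants form a line if $\mu$ and $\mu^*$ agree on the coroots of $K$, and vanish otherwise. An invariant tensor has a non-zero component along $v_+\otimes v_+$, so the flip fixes it.
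\end{proof}

For a smooth function $a$ on $\ft$ supported in $|t|<\epsilon$, we set
\[
 I_N[a](\xi)=\int_\ft a(t)\,\e\bigl(NQ(t)+N\ip t\xi\bigr)dt .
\]
The Poisson summation formula gives
\begin{equation}\label{Poisson}
 \sum_{\mu\in\Lambda^*-Ny}a(\mu/N)\,\e\bigl(NQ(\mu/N)+\ip\mu\xi\bigr)
 =\vol(\Lambda)N^r\sum_{\eta\in\Lambda}\e(N\ip\eta y)\,I_N[a](\xi+\eta).
\end{equation}
Put $\epsilon'=(|E|+1)\epsilon$. For $|\xi|\ge\epsilon'$ the phase has gradient of size at least $|\xi|/(|E|+1)$. Integration by parts shows that in this range
\begin{equation}\label{nonstat}
 I_N[a](\xi)\text{ and all its derivatives are }O\bigl((N|\xi|)^{-L}\bigr)\text{ for every }L .
\end{equation}
We fix a smooth radial function $\varsigma$ on $\fh$, equal to $1$ for $|\xi|\le\epsilon'$ and supported in $|\xi|<2\epsilon'$.

Now let $a$ be $W_y$-invariant. By Dadok's theorem~\cite{Dad} it extends to a smooth invariant function on $\fh$. Let $J$ be the invariant analytic function on $\fh$ which restricts to $\cA_{\rho_y}/\varpi$. It does not vanish near $0$. For small $\epsilon$ we define class functions on $\widetilde H$ by
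\begin{align*}
 \mathcal K_N(u)&=\sum_{\mu\in D_N}a(\mu/N)\,\e\bigl(NQ(\mu/N)\bigr)\varpi(\mu)\ch_\mu(u),\\
 \mathcal L_N(\exp\xi)&=\frac{\varsigma(\xi)}{J(\xi)}\int_\fh a(t)\,\e\bigl(NQ(t)+N\ip t\xi\bigr)dt\qquad(|\xi|<2\epsilon'),
\end{align*}
with $\mathcal L_N=0$ elsewhere.

\begin{lemma}\label{lem:kernel}
Uniformly on compact subsets of $\widetilde H$,
\[
 \mathcal K_N(u)=\mathrm{const}\cdot N^{\dim H}\sum_{\eta\in\Lambda/\Lambda_y}\e\bigl(\ip{\eta}{Ny+\rho_y}\bigr)\,\mathcal L_N(u\exp\eta)+O(N^{-\infty}).
\]
\end{lemma}

\begin{proof}
Put $u=\exp\xi$ with $\xi\in\ft$, and multiply by $\cA_{\rho_y}(\xi)$. The left side becomes $N^{|R_y^+|}$ times \eqref{Poisson} with amplitude $\varpi a$. For the right side we use Harish-Chandra's formula~\cite{HC}: for an invariant test function $\varphi$ on $\fh$ and $\xi\in\ft$,
\[
 \varpi(\xi)\int_\fh\varphi(t)\,\e(\ip t\xi)\,dt=\mathrm{const}\int_\ft\varpi(t)\varphi(t)\,\e(\ip t\xi)\,dt .
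\]
We also use $\cA_{\rho_y}(\xi+\eta)=\e(\ip{\rho_y}\eta)\cA_{\rho_y}(\xi)$ and $\ip y{\Lambda_y}\subset\Z$. With the right constant, the main term becomes the same sum over $\eta\in\Lambda$, with $\varsigma I_N[\varpi a]$ in place of $I_N[\varpi a]$.

By \eqref{nonstat} the difference is $O(N^{-\infty})$ with all derivatives. It is also $\cA_{\rho_y}$ times a smooth function. Locally $\cA_{\rho_y}$ is a non-vanishing function times a product of affine linear forms, so dividing by it costs only finitely many derivatives.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:AEC}]
\emph{Localization.} To each $y\in\overline\fA$ we assign a radius $\epsilon$, subject to finitely many smallness conditions below which depend only on $G$, $X$ and $y$. Finitely many of the resulting balls cover $\overline\fA$. A $W\ltimes\Lambda$-invariant partition of unity splits the sum in \eqref{HT} into finitely many pieces. Each has an extra factor $\psi(\lambda/N-y)$, where $\psi$ is smooth, $W_y$-invariant and supported in $|t|<\epsilon$. It suffices to expand one piece. If $b>0$ and $y^*\ne y$, the piece vanishes for small $\epsilon$, so we exclude this case.

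Write $\lambda=Ny+\mu$ and $t=\mu/N$. For small $\epsilon$ the ball meets only the walls through $y$. Hence $\mu$ runs over $D_N$, and $\psi(t)\Delta(y+t)^{-m}=a(t)\varpi(t)^{-m}$ with $a$ smooth and $W_y$-invariant. Choose representatives $\nu_j$ of $\Lambda/p_j\Lambda$, and put $\theta_j=(\nu_j-q_jy)/p_j$. Then
\[
 F_j(y+t)=\e\Bigl(-\frac{Nq_j|t|^2}{2p_j}\Bigr)\sum_{\nu_j}\e\bigl(-NU_j(y,\nu_j)+\ip\mu{\theta_j}\bigr)\Delta(\vartheta_j+t/p_j).
\]
We expand $\Delta$ as a sum over $w_j\in W$. We then antisymmetrize in $t$ over $W_y$, which does not change $F_j(y+t)$. Our piece becomes a finite linear combination, with coefficients independent of $N$, of the sums
\begin{equation}\label{piece}
 N^{m|R_y^+|}\,\e\Bigl(-N\sum_jU_j(y,\nu_j)\Bigr)\sum_{\mu\in D_N}a(\mu/N)\,\e\bigl(NQ(\mu/N)\bigr)\,
 \varepsilon_{Ny+\mu}^{\,b}\frac{\prod_j\cA_\mu(\theta_j')}{\varpi(\mu)^m},
\end{equation}
where $\theta_j'=\theta_j+w_j\rho/(Np_j)$.

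\emph{The phases.} Apply Lemmas~\ref{lem:char} and~\ref{lem:kernel} to \eqref{piece}. Since $dz$ has compact support, only finitely many $\eta$ occur, and they lie in a finite set independent of small $\epsilon$. We absorb $\eta$ into $\theta_1$, using the remark after \eqref{S}. Up to powers of $N$ and factors analytic in $1/N$, we are left with finitely many terms
\begin{equation}\label{osc}
 \e\bigl(NS(y,\vec\theta)\bigr)\int_{\mathcal Y}\mathcal L_N\bigl(\Pi_{\vec\theta'}(z)\bigr)dz .
\end{equation}
Let $\mathcal Z$ be the compact set of solutions of $\Pi_{\vec\theta}(z)=1$ in the support of $dz$. If $\mathcal Z$ is empty, then \eqref{osc} vanishes for small $\epsilon$ and large $N$.

Otherwise $S(y,\vec\theta)\in\CS(X)$ by Proposition~\ref{prop:CS}. On the support of the integrand, $\log\Pi_{\vec\theta'}(z)$ equals $\log\Pi_{\vec\theta}(z)$ plus $1/N$ times a smooth function of $(z,1/N)$. So the integral is an oscillatory integral on $\fh\times\mathcal Y$ with the real analytic phase
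\[
 \Phi(t,z)=Q(t)+\ip{t}{\log\Pi_{\vec\theta}(z)}
\]
and an amplitude smooth in $(t,z,1/N)$. We expand the amplitude in $1/N$.

We now use the following theorem \cite{Mal}, \cite[Chap.~6]{AGV}. Each zero of a real analytic function $\Phi$ has a neighborhood such that $\int\varphi\,\e(N\Phi)$ has an asymptotic expansion for every smooth $\varphi$ supported there. Its terms are $N^\alpha(\log N)^k$, with $\alpha\le0$ rational of bounded denominator and $k$ bounded. Our phase vanishes on $\{0\}\times\mathcal Z$. Finitely many such neighborhoods cover this compact set, and for small $\epsilon$ they cover the support of the amplitude. This proves \eqref{logexp}.

\emph{Absence of logarithms.} Let $b=0$. By uniqueness, it suffices to expand \eqref{piece} in powers of $N^{-1/2}$ with some finite set of phases. Since $m\equiv M\pmod 2$, the summand is $W_y$-invariant, and we may sum over all $\mu\in\Lambda^*-Ny$ with $\varpi(\mu)\neq0$. Expanding each $\cA_\mu$, we reduce to finitely many sums
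\begin{equation}\label{bern}
 \sum_{\varpi(\mu)\ne0}\tilde a(\mu/N)\,\e\bigl(NQ(\mu/N)+\ip\mu\zeta\bigr)\,\varpi(\mu)^{-m}.
\end{equation}
Here $\zeta\in\ft$ is independent of $N$ and $\epsilon$, and $\tilde a$ is $a$ times an exponential independent of $N$.

Let $\beta$ be the image of the measure $\prod_\alpha B_m(s_\alpha)\,ds_\alpha$ on $[0,1]^{R_y^+}$ under $s\mapsto\sum_\alpha s_\alpha\alpha^\vee$. This is a form of the multiple Bernoulli series of~\cite{Sze}. By \eqref{Fourier}, $\int\e(\ip\mu\xi)\,d\beta(\xi)$ equals $\mathrm{const}\cdot\varpi(\mu)^{-m}$ if $\varpi(\mu)\ne0$, and $0$ otherwise. By \eqref{Poisson} and \eqref{nonstat}, the sum \eqref{bern} equals
\[
 \mathrm{const}\cdot N^r\sum_{\eta\in\Lambda}\e(N\ip\eta y)\int\bigl(\varsigma I_N[\tilde a]\bigr)(\xi+\zeta+\eta)\,d\beta(\xi)+O(N^{-\infty}),
\]
and only finitely many $\eta$ contribute.

As a linear image of a polynomial density on a cube, $\beta$ has a piecewise polynomial density on the span of $R_y^+$, with finitely many polyhedral pieces. Thus, for small $\epsilon$, each relevant translate of $\beta$ agrees on $|\xi|<2\epsilon'$ with a finite sum of homogeneous measures $s^{i-1}ds\,d\omega_i$. Here $s=|\xi|$, $i\in\Z_{>0}$, and $\omega_i$ is a finite measure on the unit sphere. If $R_y^+$ is empty, it agrees instead with zero or with a point mass at $0$, and we put $i=0$.

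If $E=0$, then $I_N[\tilde a](\xi)$ is a fixed Schwartz function of $N\xi$. Each homogeneous measure then gives a multiple of $N^{-i}$, up to $O(N^{-\infty})$. If $E\ne0$, stationary phase gives, uniformly in $\xi$,
\[
 I_N[\tilde a](\xi)\simeq\e\Bigl(-\frac{N|\xi|^2}{2E}\Bigr)\sum_{k\ge0}N^{-r/2-k}a_k(\xi)
\]
with $a_k$ smooth. This settles the point mass. For $i>0$ there remain integrals $\int_0^\infty\e(-Ns^2/2E)\,s^{i-1}\varphi(s)\,ds$ with $\varphi\in C_c^\infty([0,\infty))$. These have expansions in powers of $N^{-1/2}$, and the proof is complete.
\end{proof}

\section{Asymptotic Expansion for Seifert Homology Spheres}\label{sec:sphere}

In this section $G=\mathrm{SU}(2)$, $M\ge3$, and $p_1,\dots,p_M\ge2$ are pairwise coprime. We put $P=\prod_jp_j$ and $\hat p_j=P/p_j$. The manifold $X=\Sigma(p_1,\dots,p_M)$ has $g=b=0$ and $\sum_jq_j\hat p_j=1$. We use repeatedly that a non-empty sum of non-integral rationals with pairwise coprime denominators is not an integer. In particular, $\delta\ne1$ whenever we apply Lemma~\ref{lem:pos}.

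\subsection{Lattice Points and Eichler Integrals}

For $\vec\ell\in\Z^M$ with $0<\ell_j<p_j$, Hikami's periodic function $\chi^{\vec\ell}_{2P}(n)$ equals $-\prod_j\epsilon_j$ when $n\equiv P(1+\sum_j\epsilon_j\ell_j/p_j)\pmod{2P}$ with $\epsilon_j=\pm1$, and is zero otherwise. Put
\[
 C_{\vec p}(\vec\ell)=\sum_{n=1}^{2P}\chi_{2P}^{\vec\ell}(n)\,B_{M-2}\Bigl(\frac n{2P}\Bigr).
\]
Up to a non-zero factor, this is the limiting value at integers $\tau$ of the Eichler integral $\sum_{n\ge0}n^{M-3}\chi_{2P}^{\vec\ell}(n)\,\e(n^2\tau/4P)$ (cf.~\cite{LZ,Hik4}).

Let $\Gamma$ be the group which replaces an even number of the $\ell_j$ by $p_j-\ell_j$. It preserves $\chi_{2P}^{\vec\ell}$. It acts freely because at most one $p_j$ is even, so there are $D=2^{1-M}\prod_j(p_j-1)$ orbits. Let $\gamma(\vec p)$ be the number of orbits on which $C_{\vec p}\ne0$. The following was conjectured in \cite[Conj.~1]{Hik4}, and proved for $M=3,4$ in \cite{Hik3,Hik4}.

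\begin{theorem}\label{thm:lattice}
For every $M\ge3$,
\[
 D-\gamma(\vec p)=\#\Bigl\{\vec\ell\in\Z_{>0}^M\Bigm|\sum_j\frac{\ell_j}{p_j}<1\Bigr\}.
\]
Moreover, $C_{\vec p}(\vec\ell)\ge0$ for all $\vec\ell$.
\end{theorem}

\begin{proof}
The $2^M$ residues in the support of $\chi^{\vec\ell}_{2P}$ are distinct and non-zero. Since $1+\epsilon_1\theta\equiv-\epsilon_1(1-\theta)\pmod2$, we have
\[
 C_{\vec p}(\vec\ell)=v\bigl(1-\ell_1/p_1,\ \ell_2/p_2,\dots,\ell_M/p_M\bigr).
\]
By Lemma~\ref{lem:pos} this is non-negative. It vanishes exactly when $(\ell_j/p_j)_j$ is at $\ell^1$-distance less than $1$ from an \emph{even} vertex. Such a vertex is unique, since even vertices are at distance at least $2$ from each other. The group $\Gamma$ permutes the even vertices simply transitively. So each orbit with $C_{\vec p}=0$ contains exactly one point at distance less than $1$ from the origin.
\end{proof}

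\subsection{Growth Rate at Each Chern--Simons Value}

Put
\[
 f(s)=\frac{\prod_j\sin(\pi s/p_j)}{\sin^{M-2}(\pi s)},\qquad \Psi(s)=\e\Bigl(-\frac{Ns^2}{4P}\Bigr)f(s).
\]
The formula of Lawrence and Rozansky~\cite{LR}, in our normalization, is
\begin{equation}\label{LR}
 Z(X;N)=\frac{\mathrm{e}^{3\pi\I/4-\pi\I\phi/2N}}{\sqrt P}\cdot\frac1N\sum_{0<k<2PN,\ N\nmid k}\Psi(k/N).
\end{equation}
Here $\phi=3-1/P+12\sum_j\mathrm{s}(\hat p_j,p_j)$, and $\mathrm{s}$ is the Dedekind sum. Let $\mathcal S$ be the set of Chern--Simons invariants of irreducible flat connections. For $S\in\mathcal S$, let $d_S$ be the largest dimension of a component of their moduli space on which $\CS=S$.

\begin{theorem}\label{thm:growth}
For all $N\ge2$,
\begin{equation}\label{exact}
 Z(X;N)=\frac{\mathrm{e}^{3\pi\I/4-\pi\I\phi/2N}}{\sqrt P}\Biggl(\int_{\mathrm{e}^{-\pi\I/4}\mathbb{R}}\Psi(s)\,ds+\sum_{S\in\mathcal S}\e(NS)\,H_S(N)\Biggr),
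\end{equation}
where each $H_S$ is a non-zero polynomial of degree exactly $d_S/2$. The growth rate conjecture holds for $X$.
\end{theorem}

The shape of \eqref{exact} and the bound $\deg H_S\le d_S/2$ are due to \cite{LR,AHLMSS}. We derive them again, because the equality needs the contribution of each component separately.

We first label the components. We may assume that $p_j$ is odd and $q_j$ is even for $j\ge2$, so that $q_1$ is odd. Let $\Theta$ be the set of $\vec\theta\in[0,1]^M$ with $p_1\theta_1\in\Z$ and $p_j\theta_j\in2\Z$ for $j\ge2$. For $\vec\theta\in\Theta$ put
\[
 \mathcal J=\{j\mid0<\theta_j<1\},\qquad d=|\mathcal J|,\qquad n(\vec\theta)=P\sum_j\theta_j .
\]
Let $\theta^\flat=(\theta_j)_{j\in\mathcal J}$, except that when $\theta_1=1$ its first entry $x$ is replaced by $1-x$. We call $\vec\theta$ \emph{admissible} if $d\ge3$ and $\delta(\theta^\flat)>1$.

The group $\pi_1(X)$ is generated by $x_1,\dots,x_M$ and a central element $x_0$, with $x_j^{p_j}x_0^{q_j}=1$ and $x_1\cdots x_M=1$. Its reducible SU(2) representations are trivial. An irreducible one sends $x_0$ to $\pm1$ and $x_j$ into $\cC(\theta_j)$, for some $\vec\theta\in\Theta$ with $d\ge3$. Since $-\cC(x)=\cC(1-x)$, Lemma~\ref{lem:pos} shows that such representations exist exactly for the admissible $\vec\theta$. By Fintushel and Stern~\cite{FS}, their conjugacy classes form a closed manifold of dimension $2d-6$, on which $h^0_A=0$ and $h^1_A=2d-6$. Their Chern--Simons invariant is $-n(\vec\theta)^2/4P$ \cite{FS,KK}. This is also what \eqref{S} gives, since $q_j^*\equiv\hat p_j\pmod{p_j}$.

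\begin{proof}[Proof of Theorem~\ref{thm:growth}]
\emph{Residues.} We use the contour argument of \cite{LR}. The function $\widetilde\Psi(s)=\Psi(s)/(1-\e(-Ns))$ satisfies $\widetilde\Psi(s)-\widetilde\Psi(s+2P)=\Psi(s)$. It is regular at $0$ and $2P$, where $f$ has double zeros. It has Gaussian decay in the strip between $\mathrm{e}^{-\pi\I/4}\mathbb{R}$ and its translate by $2P$. Its residue at $k/N$ with $N\nmid k$ is $\Psi(k/N)/(2\pi\I N)$. At the integers we use $\mathrm{e}^{xz}/(1-\mathrm{e}^z)=-\sum_kB_k(x)z^{k-1}/k!$. The residue theorem gives
\begin{gather}
 \frac1N\sum_{0<k<2PN,\ N\nmid k}\Psi(k/N)=\int_{\mathrm{e}^{-\pi\I/4}\mathbb{R}}\Psi(s)\,ds+\sum_{n=1}^{2P-1}\e\Bigl(-\frac{Nn^2}{4P}\Bigr)R_n,\notag\\
 R_n=-\frac1N\sum_{k\ge0}\frac{(-2\pi\I N)^k}{k!}\,\overline B_k\Bigl(\frac n{2P}\Bigr)\,[t^{-k}]\Bigl(\e\Bigl(-\frac{Nt^2}{4P}\Bigr)f(n+t)\Bigr),\label{Rn}
\end{gather}
where $[t^{-k}]$ denotes the Laurent coefficient at $t=0$.

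\emph{The contribution of one label.} By the Chinese remainder theorem, each residue modulo $2P$ is uniquely of the form $n\equiv P\sum_j\epsilon_j\theta_j$. Here $\vec\theta\in\Theta$, $\epsilon_j=\pm1$ for $j\in\mathcal J$, and $\epsilon_j=1$ otherwise. As $P\theta_i\theta_j$ is even for $i\ne j$, the class of $n^2$ modulo $4P$ does not depend on $\epsilon$. For $\vec\theta\neq0$ we let $H_{\vec\theta}=\sum_\epsilon R_n$.

The integer $n/p_j-\hat p_j\epsilon_j\theta_j$ is even for $j=1$, and has the parity of $n$ for $j\ge2$. Hence
\begin{equation}\label{fn}
 f(n+t)=(-1)^n\,\frac{\prod_j\sin\pi(\hat p_j\epsilon_j\theta_j+t/p_j)}{\sin^{M-2}\pi t}
 =\sum_{I\subset\mathcal J}\Bigl(\prod_{j\in I}\epsilon_j\Bigr)f_I(t).
\end{equation}
By the addition formula, $f_I$ is independent of $\epsilon$ and is $O(t^{2-|I|})$. Therefore only the sets with $|I|\ge k+2$ enter the $k$-th term of \eqref{Rn}. In particular the term $k=0$ vanishes after summation over $\epsilon$. So $H_{\vec\theta}$ is a polynomial in $N$, and it is zero if $d\le2$.

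Let $d\ge3$. We have $n/2P\equiv\frac12\sum_{j\in\mathcal J}\epsilon'_j\theta^\flat_j\pmod1$, where $\epsilon'=\epsilon$, except that the first sign is reversed when $\theta_1=1$. If $\vec\theta$ is not admissible, then $\overline B_k(n/2P)$ has degree at most $k$ in $\epsilon$, by Lemma~\ref{lem:pos}(i). Its product with $\prod_{j\in I}\epsilon_j$ sums to zero for $|I|>k$. Thus $H_{\vec\theta}=0$.

Let $\vec\theta$ be admissible. In the $k$-th term of \eqref{Rn}, the power $(Nt^2)^i$ from the Gaussian contributes only if $k+2i\le d-2$, and it gives $N^{k+i-1}$. So $\deg H_{\vec\theta}\le d-3$, and only $k=d-2$, $i=0$ reaches this degree. By \eqref{fn},
\[
 \lim_{t\to0}t^{d-2}f(n+t)=\frac{(-1)^n\,\pi^{2-d}}{\prod_{j\notin\mathcal J}p_j}\prod_{j\in\mathcal J}\epsilon_j'\sin(\pi\hat p_j\theta_j).
\]
Here, when $\theta_1=1$, the factor $\cos\pi\hat p_1=-1$ has changed $\epsilon$ into $\epsilon'$. By \eqref{v}, the coefficient of $N^{d-3}$ in $H_{\vec\theta}$ is
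\begin{equation}\label{lead}
 \frac{(-1)^{n(\vec\theta)+d}}{4\,(d-2)!}\cdot\frac{v(\theta^\flat)}{\prod_{j\notin\mathcal J}p_j}\prod_{j\in\mathcal J}2\I\sin(\pi\hat p_j\theta_j).
\end{equation}
We obtain \eqref{exact}, where $H_S$ is the sum of $H_{\vec\theta}$ over the admissible $\vec\theta$ with $-n(\vec\theta)^2/4P\equiv S$.

\emph{No cancellation.} Fix $S\in\mathcal S$ and put $d=d_S/2+3$. The coefficient of $N^{d_S/2}$ in $H_S$ is the sum of \eqref{lead} over the labels in $H_S$ with $|\mathcal J|=d$, and there is at least one. The value $S$ determines $n(\vec\theta)^2$ modulo $4$, and so the parity of $n(\vec\theta)$. The number $v(\theta^\flat)$ is rational by \eqref{v}, and positive by Lemma~\ref{lem:pos}(ii). Up to sign, the coefficient is therefore
\[
 \sum_{\vec\theta}c_{\vec\theta}\prod_{j\in\mathcal J}\bigl(\mathrm{e}^{\pi\I\hat p_j\theta_j}-\mathrm{e}^{-\pi\I\hat p_j\theta_j}\bigr)\in\mathbb{Q}(\mathrm{e}^{\pi\I/P}),\qquad c_{\vec\theta}\in\mathbb{Q}_{>0}.
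\]
Choose an integer $\kappa$ with $\kappa\hat p_1\equiv1\pmod{2p_1}$ and $\kappa\hat p_j\equiv1\pmod{p_j}$ for $j\ge2$. It is prime to $2P$, and $\kappa\hat p_j\theta_j\equiv\theta_j\pmod2$ for all $j$ and all $\vec\theta\in\Theta$. The automorphism $\mathrm{e}^{\pi\I/P}\mapsto\mathrm{e}^{\pi\I\kappa/P}$ sends our sum to
\[
 (2\I)^d\sum_{\vec\theta}c_{\vec\theta}\prod_{j\in\mathcal J}\sin\pi\theta_j .
\]
Every term of the last sum is positive. So the coefficient is not zero, and $\deg H_S=d_S/2$.

Finally, $f(s)=\pi^2s^2/P+O(s^4)$, so the integral in \eqref{exact} has an expansion starting with a non-zero multiple of $N^{-3/2}$. This is the predicted exponent for the trivial connection, where $h^0_A=3$ and $h^1_A=0$. Hence every $W_S$ has the conjectured leading exponent.
\end{proof}

\begin{coro}
We have $0<\limsup_{N\to\infty}N^{3-M}|Z(X;N)|<\infty$. The WRT invariants of $X$ determine the set $\mathcal S$ and all the dimensions $d_S$.
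\end{coro}

\begin{proof}
There is a $\vec\theta\in\Theta$ with all $\theta_j\in[\frac13,\frac23]$. It has $d=M$ and $\delta\ge M/3\ge1$, so it is admissible. Now use Theorem~\ref{thm:growth} and the uniqueness of the expansion.
\end{proof}

\section{Examples}\label{sec:ex}

Throughout this section $G=\mathrm{SU}(2)$. We identify $\ft$ with $\mathbb{R}$ so that $\Lambda=2\Z$ and $\ip{y}{y'}=yy'/2$. Then $\fA=(0,1)$, $\Delta(y)=2\sin\pi y$, and $\varepsilon_\lambda=(-1)^{\lambda-1}$.

\subsection{The Hantzsche--Wendt Manifold}

This flat manifold $X_{\mathrm{HW}}$ is Seifert fibered over $\mathbb{RP}^2$, with singular fibers $(2,1)$ and $(2,-1)$.

\begin{theorem}\label{thm:HW}
We have
\[
 |Z(X_{\mathrm{HW}};N)|=\sqrt{\frac2N}\sum_{0<j<N,\ j\ \mathrm{odd}}\cot\frac{\pi j}{2N}=\frac{\sqrt{2N}}{\pi}\log N+O(\sqrt N).
\]
There is no expansion \eqref{AEC} with Puiseux series for $X_{\mathrm{HW}}$, whatever finite set of real phases is used.
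\end{theorem}

\begin{proof}
A fiber $(1,0)$ has $F_j=\Delta$ and cancels from \eqref{HT}. So we may take $M=2$, $b=1$ and $m=1$, and then $|c|=2^{-3/2}$. For $y=\lambda/N$, the terms $\nu=0,2$ give
\[
 F_1(y)=2\,\e(-Ny^2/8)\sin\frac{\pi y}2\,\bigl(1-(-1)^{\lambda+N}\bigr),\qquad F_2(y)=\overline{F_1(y)} .
\]
Only odd $\lambda+N$ contribute, and for these $\varepsilon_\lambda=(-1)^N$ and $F_1F_2/\Delta=4\tan(\pi\lambda/2N)$. Putting $j=N-\lambda$ gives the first equality. The second follows from $\cot x=1/x+O(1)$ on $(0,\pi/2]$.

Suppose that a Puiseux expansion exists, and let $\alpha$ be its largest exponent. Then $N^{-\alpha}|Z|$ is bounded and, by the mean value argument, does not tend to zero. The first property forces $\alpha>\frac12$, and the second forces $\alpha\le\frac12$.
\end{proof}

\subsection{Homology Spheres}

For $\Sigma(2,3,5,7)$ and $\vec\ell=(1,1,1,1)$, formula \eqref{rec} gives $C_{\vec p}=2(\frac{12}{35}-\frac16)=\frac{37}{105}$, which is the value tabulated in \cite{Hik4}.

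For $\Sigma(2,5,21)$, the admissible labels $(\frac12,\frac25,\frac4{21})$ and $(\frac12,\frac25,\frac{10}{21})$ both have $S=-\frac{361}{840}$. Their terms \eqref{lead} are proportional to $-\sin\frac{2\pi}{21}$ and $+\sin\frac{5\pi}{21}$. So opposite signs do occur before the Galois conjugation.

For $\Sigma(9,25,49)$, the label $(\frac23,\frac25,\frac27)$ is admissible and $n^2/4P=71^2$. Thus $0\in\mathcal S$ and $H_0\ne0$. In \cite[Thm.~1.1]{AHLMSS} the polynomial terms are listed for $S\ne0$ only, and this example shows that $S=0$ must be allowed.

\subsection{A Lens Space}

The exact growth rate does not extend to rational homology spheres. By Jeffrey's formula~\cite{Jef}, $Z(L(25,2);N)$ is, up to orientation and a non-zero factor,
\[
 \sum_\pm\pm\,\mathrm{e}^{\pm\pi\I/25N}\sum_{n\bmod25}\e\Bigl(\frac{2Nn^2+(2\pm1)n}{25}\Bigr).
\]
The phase $S=0$ comes from the $n$ divisible by $5$, and these terms sum to zero for each sign. So $W_0$ vanishes identically.

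\section{Discussions}

The form of the large $N$ expansion is now known for all Seifert manifolds and all $G$. The conjecture \eqref{AEC} holds over an orientable base, and Theorem~\ref{thm:HW} shows that this hypothesis cannot be dropped. It seems natural to restate the conjecture for general 3-manifolds in the form \eqref{logexp}.

We have not determined which non-orientable bases produce logarithms, nor the largest power of $\log N$. The exact growth rate is proved only for SU(2) and homology spheres. Our argument uses the rationality of the volumes $v$, and in higher rank the reducible connections would need a separate treatment. Finally, \eqref{lead} gives the leading coefficients explicitly, but we have not compared them with the Reidemeister torsion and the spectral flow in Witten's semiclassical formula. Such a comparison is announced in \cite{AHLMSS}.

\end{document}
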